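\documentclass[reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage{hyperref}
\usepackage[inner=1.0in,outer=1.0in,bottom=1.0in,top=1.0in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\disc}{\operatorname{disc}}
\newcommand{\meas}{\operatorname{meas}}

\begin{document}
\title[Fourth moments along a geodesic and nodal domains]{Fourth moments along a geodesic and the nodal domains of Hecke--Maass cusp forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the fourth moment of Hecke--Maass cusp forms along a fixed segment $\beta$ of the imaginary axis, on average over a short spectral window. As an application, we count the nodal domains that meet $\beta$. Jung showed that almost all even forms with $|t_\phi-T|<T^{1/3}$ have more than $t_\phi^{1/8-\epsilon}$ such domains. In the same window we raise the exponent from $1/8$ to $11/12$, and in windows of length $T^{1/2}$ we obtain the optimal exponent $1$. In windows of length $T^{1/2+\epsilon}$, the number of these domains has exact order $t_\phi$ for all but an arbitrarily small proportion of the even forms. All results are unconditional.
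\end{abstract}
\maketitle

\section{Introduction}

Write $\mathbb X=SL_2(\mathbb Z)\backslash\mathbb H$ for the modular surface. Throughout, $\phi$ is a real-valued Hecke--Maass cusp form on $\mathbb X$ of $L^2$-norm one, taken up to sign, with Laplace eigenvalue $1/4+t_\phi^2$ and Hecke eigenvalues $\lambda_\phi(n)$. It is even if $\phi(-\bar z)=\phi(z)$. Otherwise it is odd and vanishes on the imaginary axis. We put
\[
\mathcal E(T,H)=\{\phi\text{ even}~:~|t_\phi-T|<H\},\qquad L_\phi=L(1,\mathrm{sym}^2\phi).
\]
By Weyl's law, $\mathcal E(T,T^\theta)$ has $\asymp T^{1+\theta}$ elements for fixed $0<\theta<1$.

\subsection{Nodal domains meeting a fixed segment}
Fix a compact segment $\beta\subset\{iy:y>0\}$ of positive length, and let $N^\beta(\phi)$ be the number of connected components of $\mathbb X\setminus\{\phi=0\}$ that meet $\beta$. For even $\phi$ one has
\begin{equation}\label{upper}
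N^\beta(\phi)\ll_\beta t_\phi
\end{equation}
(see \cite{TZ,GRS}), and the random wave model predicts that this is the true order. Ghosh, Reznikov and Sarnak \cite{GRS} obtained the lower bound $t_\phi^{1/12-\epsilon}$ for long $\beta$ from the Lindel\"of Hypothesis. The first unconditional power of $t_\phi$ is due to Jung.

\begin{theorem}[\cite{Jung}]\label{jung}
Given $\epsilon>0$, the inequality $N^\beta(\phi)>t_\phi^{1/8-\epsilon}$ fails for only $O(T^{4/3-\epsilon/2})$ forms in $\mathcal E(T,T^{1/3})$.
\end{theorem}

Zenz \cite{Zenz} recently proved $N^\beta(\phi)\gg t_\phi^{1/6-\epsilon}$ for every even form. We have not found a larger unconditional exponent in the literature, even for almost all forms. The bound $t_\phi^{1-\epsilon}$ was derived by Ki \cite{Ki} from the Lindel\"of Hypothesis together with the conjecture $\int_\beta\phi^4\,ds\ll t_\phi^\epsilon$. These hypotheses were weakened in \cite{KKL}, and the first was removed in \cite{Zenz}. We prove the following.

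\begin{theorem}\label{thmA}
Fix $\beta$, $\frac13\le\theta\le\frac12$ and $0<\epsilon<1$. Then all but $O(T^{1+\theta-\epsilon/3})$ forms in $\mathcal E(T,T^\theta)$ satisfy
\[
N^\beta(\phi)>t_\phi^{\frac34+\frac\theta2-\epsilon}.
\]
\end{theorem}

The exponent is $11/12$ in the window of Theorem \ref{jung}. At $\theta=1/2$ it is $1$, which is optimal by \eqref{upper}. For larger $\theta$ there is no loss of $t_\phi^\epsilon$.

\begin{theorem}\label{thmB}
Fix $\beta$ and $\frac12<\theta<1$. Then, uniformly in $\eta>0$, all but $O(\eta^{1/2}T^{1+\theta})$ forms in $\mathcal E(T,T^\theta)$ satisfy
\[
N^\beta(\phi)>\eta\,t_\phi.
\]
\end{theorem}

Thus $N^\beta(\phi)\asymp t_\phi$ for, say, $99\%$ of the forms in each such window, and the mean of $N^\beta(\phi)$ over the window is $\asymp T$.

\begin{remark}
The expected bound $N^\beta(\phi)\gg t_\phi$ for every even form remains open. Our method averages over the spectrum and does not remove the exceptional set. In Theorem \ref{thmB}, a set of density one is obtained only by letting $\eta\to0$, although this may happen arbitrarily slowly.
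\end{remark}

\subsection{Fourth moments along the geodesic}
Theorem \ref{thmB} rests on the following sharp average form of the conjecture assumed by Ki.

\begin{theorem}\label{thmC}
Fix $\beta$ and $\frac12<\theta<1$. Then
\[
\sum_{\phi\in\mathcal E(T,T^\theta)}L_\phi\int_\beta\phi^4\,ds\ll T^{1+\theta}.
\]
\end{theorem}

In shorter windows we still obtain a bound of the expected size, after restricting $\phi|_\beta$ to a narrow band of frequencies. Put $f_\phi(u)=\phi(ie^u)$ and $\beta=\{ie^u:u\in I\}$. Fix a nonzero real function $\psi\in C_0^\infty(-1,1)$, and for $0<\delta\le1$ let
\begin{equation}\label{filter}
F_\phi(u,\xi)=\int f_\phi\Big(u+\frac v{\delta T}\Big)e^{i\xi v/\delta}\psi(v)\,dv,\qquad \xi\in\Xi=\Big\{\frac15\le|\xi|\le\frac45\Big\}.
\end{equation}
This selects the frequencies of $f_\phi$ within about $\delta T$ of $-\xi T$, so $|F_\phi|^2$ should be of size $\delta$.

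\begin{theorem}\label{thmD}
Fix $\beta$, $\frac13\le\theta<\frac12$ and $\epsilon>0$, and let $\delta=T^{\theta/2-1/4}$. Then
\[
\sum_{\phi\in\mathcal E(T,T^\theta)}\int_\Xi\int_I|F_\phi(u,\xi)|^4\,du\,d\xi\ll\delta^2T^{1+\theta+\epsilon}.
\]
\end{theorem}

\begin{remark}
The idea of bounding a spectral fourth moment by counting pairs of matrices of equal determinant comes from the work of Khayutin, Nelson and Steiner on theta functions \cite{KS,KNS}, which treats the weight and level aspects. Steiner \cite{St} studies the dependence on the eigenvalue, and Assing and Humphries \cite{AH} bound the fourth moment at a Heegner point over dyadic windows. Lemma \ref{sieve} below, combined with the pre-trace formula as used in \cite{IS}, is a form of the same idea. What we add is the cancellation coming from the integral along $\beta$, and the observation that it goes further for narrow bands.

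For second moments in short windows, see \cite{WWZ}, where the variance estimate of \cite{Jung} is extended to windows of length $T^{1/5}$, and \cite{SZ}, which concerns the restriction to the imaginary axis. We do not use these estimates.
\end{remark}

\section{Outline of the proof and preliminary results}

We first bound $\sum L_\phi|F_\phi|^4$ by the mean square, over $n\ll T$, of the sums $\sum\lambda_\phi(n)F_\phi^2$ with suitable spectral weights. The pre-trace formula turns each of these into a sum over integer matrices $\gamma$ of determinant $n$, with phase $tD_\gamma(u)$, where $D_\gamma(u)$ is the distance from $ie^u$ to $\gamma ie^u$. After squaring and integrating in $t$ and $u$, a pair $(\gamma_1,\gamma_2)$ contributes only if the graphs of $D_{\gamma_1}$ and $D_{\gamma_2}$ are nearly tangent. This forces an integral binary quadratic form to have small discriminant, and such pairs can be counted with the divisor bound.

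For a narrow band, only matrices with $a+d$ or $a-d$ small survive. For these, $D_\gamma''$ is a function of $D_\gamma$ and $D_\gamma'$ up to an error of order $\delta^2$, rather than $\delta$. As a result the off-diagonal terms contribute about $\delta^4T^{3/2}$, against $\delta^2T^{1+\theta}$ from the diagonal. The two agree for the value of $\delta$ in Theorem \ref{thmD}.

In the proofs $T$ is large and $\epsilon>0$ is small. We write $X\lessapprox Y$ for $X\ll T^{C\epsilon}Y$ with $C$ absolute, and call a quantity negligible if it is $O(T^{-K})$ for every $K$. Implied constants may depend on $I$, $\theta$, $\epsilon$, fixed cutoffs, and orders of differentiation or decay. The variable $u$ stays in a fixed bounded neighborhood of $I$. We set $\hat g(\tau)=\int g(r)e^{-ir\tau}dr$, and fix $\omega\in C_0^\infty(-2,2)$ with $0\le\omega\le1$ and $\omega=1$ on $[-1,1]$.

\subsection{A lower bound of large sieve type}
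An even form has the expansion
\begin{equation}\label{fourier}
\phi(x+iy)=c_\phi\sqrt y\sum_{n\ne0}\lambda_\phi(|n|)K_{it_\phi}(2\pi|n|y)e^{2\pi inx},\qquad c_\phi^2=\frac{2\cosh\pi t_\phi}{L_\phi}.
\end{equation}
By \cite{HL} and \cite{Kuz} respectively,
\begin{equation}\label{weights}
L_\phi\gg t_\phi^{-\epsilon},\qquad \sum_{\phi\in\mathcal E(T,H)}L_\phi^{-1}\ll HT\quad(\log T\le H\le T).
\end{equation}

\begin{lemma}\label{sieve}
For complex numbers $b_\phi$ indexed by the even forms with $T/2\le t_\phi\le2T$,
\[
\sum_\phi L_\phi|b_\phi|^2\ll\frac1T\sum_{n\ge1}\int_{n\cosh r\le3T}\Big|\sum_\phi b_\phi\lambda_\phi(n)e^{irt_\phi}\Big|^2dr.
\]
\end{lemma}
\begin{proof}
The left side is comparable to the squared norm of $\sum b_\phi c_\phi^{-1}\cosh(\pi t_\phi/2)\phi$. The strip $|x|\le\frac12$, $y\ge\frac12$ contains a fundamental domain, so by Parseval's identity the left side is
\[
\ll\sum_{n\ge1}\int_{\pi n}^\infty\Big|\sum_\phi b_\phi\lambda_\phi(n)\cosh(\pi t_\phi/2)K_{it_\phi}(x)\Big|^2\frac{dx}x.
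\]
Split the integral into ranges $[X,2X]$ with $X=2^j\pi n$, and use \cite[10.32.7]{DLMF}:
\[
\cosh(\pi t/2)K_{it}(x)=\frac12\int_{-\infty}^\infty\cos(x\sinh r)e^{irt}dr.
\]
Take $V\in C_0^\infty(\frac1{16},8)$ equal to $1$ on $[\frac18,4]$. Where $V(X\cosh r/T)\neq1$, the phases $x\sinh r\pm tr$ have first derivative $\gg T+X\cosh r$ in absolute value, and higher derivatives $\ll X\cosh r$. By integration by parts, we may insert $V(X\cosh r/T)$ with an error $O((T+X)^{-K})$. These errors contribute $O(T^{-10}\sum|b_\phi|^2)$ in total, which is absorbed by the left side.

Let $S_n(r)$ be the inner sum in the statement. Plancherel's theorem in the variable $\sinh r$ bounds what remains of the range $[X,2X]$ by a constant times
\[
\int\big|S_n(r)V(X\cosh r/T)\big|^2\frac{dr}{X\cosh r}.
\]
On the support, $X\cosh r\asymp T$ and $n\cosh r\le3T$. Each $r$ occurs for $O(1)$ values of $X$.
\end{proof}

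\subsection{Selberg transform}
Take a smooth partition of unity $1=\chi_*(r)+\sum_Y\chi_Y(r)$ on $\mathbb R$. Here $Y=2^jT^{-1/2}$ with $j\ge0$, the function $\chi_Y$ is a fixed bump function of $\sinh|r|/Y$ supported in $[\frac12,2]$, and $\chi_*$ is supported in $\sinh|r|\le T^{-1/2}$. We need only $Y\ll T$. Put
\[
\rho=\min(Y,1),\qquad\varpi=\min(Y,1/Y).
\]
Then $\hat\chi_Y(\tau)\ll\rho(1+\rho|\tau|)^{-K}$, and $\hat\chi_*$ satisfies the same bound with $\rho=T^{-1/2}$. For a member $\chi$ of the partition and $T/2\le t\le2T$, let
\[
h_{t,\chi}(\tau)=\hat\chi(t-\tau)+\hat\chi(t+\tau).
\]
The corresponding point-pair invariant, as a function of the distance $D$, is \cite[\S1.8]{Iw}
\begin{equation}\label{abel}
k_{t,\chi}(D)=-\frac1{\sqrt2\,\pi}\int_D^\infty\frac{(2\chi(r)\cos tr)'}{\sqrt{\cosh r-\cosh D}}\,dr
=\frac1{4\pi}\int_{\mathbb R}h_{t,\chi}(\tau)P_{-\frac12+i\tau}(\cosh D)\,\tau\tanh(\pi\tau)\,d\tau.
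\end{equation}

\begin{lemma}\label{kernel}
The function $k_{t,\chi_*}(D)$ vanishes for $D>T^{-1/2}$ and is $O(T(1+TD)^{-1/2})$. The function $k_{t,\chi_Y}(D)$ vanishes for $\sinh D>2Y$, and up to a negligible error it equals
\[
(T/Y)^{1/2}\,\mathrm{Re}\big(e^{-itD}\kappa(t,D)\big),
\]
where $\kappa$ is supported in $Y/8\le\sinh D\le2Y$ and $\partial_t^i\partial_D^j\kappa\ll T^{-i}\rho^{-j}$.
\end{lemma}
\begin{proof}
The supports are visible in the first formula of \eqref{abel}. The bound for $k_{t,\chi_*}$ follows from the second, as $P_{-1/2+i\tau}(\cosh D)\ll(1+|\tau|D)^{-1/2}$ for $D\le1$.

Let $\chi=\chi_Y$. If $\sinh D\le Y/4$, the square root is smooth at scale $\rho$ on the support of $\chi$. Since $T\rho\ge T^{1/2}$, the integral is then negligible. If $\sinh D\ge Y/8$, put $r=D+x$. The integral takes the form
\[
TY^{-1/2}\,\mathrm{Re}\Big(e^{-itD}\int_0^\infty a(t,D,x)e^{-itx}x^{-1/2}dx\Big),
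\]
with $a$ supported in $x\ll\rho$ and $\partial_t^i\partial_D^j\partial_x^la\ll T^{-i}\rho^{-j-l}$. Replace $x$ by $x/t$ and integrate by parts once on $x\ge1$. This shows that the inner integral is $O(T^{-1/2})$, and that its derivatives obey the required bounds. A smooth cutoff between $\sinh D=Y/8$ and $\sinh D=Y/4$ completes the proof.
\end{proof}

\subsection{The displacement function}
Let $M_n$ be the set of integer matrices $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ of determinant $n\ge1$. The distance $D_\gamma(u_1,u_2)$ from $ie^{u_1}$ to $\gamma ie^{u_2}$ satisfies
\begin{equation}\label{cosh}
2n\cosh D_\gamma(u_1,u_2)=a^2e^{u_2-u_1}+d^2e^{u_1-u_2}+b^2e^{-u_1-u_2}+c^2e^{u_1+u_2}.
\end{equation}
Where $\sinh D_\gamma\asymp Y$, its partial derivatives of order $j\ge1$ are $O(\rho^{1-j})$. For $Y\ge1$ this follows from \eqref{cosh}, and for $Y\le1$ from the smoothness of the squared distance. We write $D=D_\gamma(u)=D_\gamma(u,u)$, use primes for $d/du$, and let $\partial_1D,\partial_2D$ be the two partial derivatives at $(u,u)$. Set
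\begin{gather*}
s=a+d,\qquad m=a-d,\qquad p=ce^u-be^{-u},\qquad q=ce^u+be^{-u},\\
A=s^2+p^2=4n\cosh^2\tfrac D2,\qquad B=m^2+q^2=4n\sinh^2\tfrac D2,\qquad\sigma=\frac{s^2}A,\qquad\mu=\frac{m^2}B.
\end{gather*}

\begin{lemma}\label{geom}
Wherever $D>0$, we have
\begin{gather}
(D')^2=4(1-\sigma)(1-\mu),\qquad(\partial_1D-\partial_2D)^2=4\sigma\mu,\label{d1}\\
D''=2\mu(1-\sigma)\coth\tfrac D2+2\sigma(1-\mu)\tanh\tfrac D2,\label{d2}\\
D'''=4D'-(D')^3-3D'D''\coth D.\label{d3}
\end{gather}
\end{lemma}
\begin{proof}
Since $2n\sinh D=\sqrt{AB}$, differentiating \eqref{cosh} gives $D'=2pq/\sqrt{AB}$ and $\partial_2D-\partial_1D=2sm/\sqrt{AB}$. This is \eqref{d1}. From $p'=q$, $q'=p$ and $A'=B'=2pq$ we get
\[
\tfrac12\sqrt{AB}\,D''=p^2+q^2-\frac{p^2q^2(A+B)}{AB}=A\mu(1-\sigma)+B\sigma(1-\mu),
\]
which is \eqref{d2}. Finally, \eqref{d3} restates $(\cosh D)'''=4(\cosh D)'$.
\end{proof}

We also note that $|q|+|q'|\asymp\max(|b|,|c|)$, and that $q'$ has at most one zero if $(b,c)\ne(0,0)$. Hence $\meas\{u:|q|\le Z\}\ll Z/\max(|b|,|c|)$, and for $R\ge1$ and $Z>0$,
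\begin{equation}\label{qcount}
\sum_{0<\max(|b|,|c|)\ll R^{1/2}}\meas\{u:|q(u)|\le Z\}\ll ZR^{1/2}.
\end{equation}

\subsection{Pairs of matrices}
By a \emph{pair} we mean two integer matrices $\gamma_1,\gamma_2$ with entries $O(T^{1/2})$ and the same determinant $n\ge1$. Quantities attached to $\gamma_i$ carry the subscript $i$. Define
\begin{gather*}
P(u)=2n(\cosh D_1-\cosh D_2)=P_-e^{-2u}+P_0+P_+e^{2u},\\
P_-=b_1^2-b_2^2,\qquad P_0=a_1^2+d_1^2-a_2^2-d_2^2,\qquad P_+=c_1^2-c_2^2,
\end{gather*}
and $\|P\|=\max(|P_-|,|P_0|,|P_+|)$. At every $u$ we have $|P|+|P'|+|P''|\asymp\|P\|$ and
\begin{equation}\label{disc}
\disc P:=P_0^2-4P_-P_+=P^2-\tfrac12PP''+\tfrac14(P')^2.
\end{equation}
Since $P''$ changes sign at most once, for $P\ne0$ and $V>0$ we have
\begin{equation}\label{sublevel}
\meas\{u:|P|+|P'|\le V\}\ll V/\|P\|.
\end{equation}
A pair is \emph{diagonal} if $P=0$, \emph{generic} if $P_-P_0P_+\ne0$, and \emph{special} otherwise. For a special pair, $|P|+|P'|\asymp\|P\|$ at every $u$.

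\begin{lemma}\label{count}
\begin{enumerate}
\item Each $\gamma_1$ belongs to $O(1)$ diagonal pairs.
\item For $\mathcal D\ge1$, the sum of $\|P\|^{-1}$ over the generic pairs with $|\disc P|\le\mathcal D$ is $\lessapprox\mathcal D+(T\mathcal D)^{1/2}$.
\item Fix $u$, and let $V>0$ and $1\le Z\ll T^{1/2}$. The number of special pairs with $\|P\|\le V$ and $|m_1|,|q_1(u)|\le Z$ is $\lessapprox ZV(V+T^{1/2})$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $l_1=b_1c_1-b_2c_2$ and $l_2=b_1c_2-b_2c_1$. As the determinants agree, $a_1d_1-a_2d_2=l_1$, and so
\begin{equation}\label{ident}
s_1^2-s_2^2=P_0+2l_1,\qquad m_1^2-m_2^2=P_0-2l_1,\qquad P_-P_+=l_1^2-l_2^2.
\end{equation}
If $P=0$, then $b_2=\pm b_1$ and $c_2=\pm c_1$, and \eqref{ident} determines $s_2^2$ and $m_2^2$. This proves (1).

Write $\mathbf b=(b_1,b_2,c_1,c_2)$. By \eqref{ident} and the divisor bound, the number of pairs with given $\mathbf b$ and $P_0$ is $\lessapprox1$ if $P_0\ne\pm2l_1$, and $\lessapprox T^{1/2}$ if $P_0=\pm2l_1\ne0$. If $P_0=l_1=0$, it is $O(ZT^{1/2})$ under the restriction $|m_1|\le Z$. Also, a nonzero value of $P_-P_+$ leaves $\lessapprox1$ choices of $\mathbf b$, because $b_1\pm b_2$ and $c_1\pm c_2$ divide it.

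For (2), fix $P_0\ne0$. There are $O(\mathcal D)$ values of $P_-P_+$. If $P_0=\pm2l_1$, then $\disc P=4l_2^2$, so there are only $O(\mathcal D^{1/2})$ values. This gives $\lessapprox\mathcal D+(T\mathcal D)^{1/2}$ pairs, and we sum over $P_0$ using $\|P\|\ge|P_0|$.

For (3), we may assume $V\ge1$. First let $P_0=l_1=0$. If $P_-P_+\ne0$, then $P_-P_+=-l_2^2$ takes $O(V)$ values. If $P_-=0\ne P_+$, then $l_1=b_1(c_1\mp c_2)=0$ forces $b_1=b_2=0$, and the opposite case is symmetric. So there are $\lessapprox V$ choices of $\mathbf b$, and $\lessapprox ZVT^{1/2}$ pairs. When $(P_0,l_1)\ne(0,0)$, there are three cases.
\begin{itemize}
\item If $P_-P_+\neq0$, then $P_0=0\ne l_1$, and there are $\lessapprox V^2$ pairs.
\item Suppose that exactly one of $P_\pm$ vanishes, say $P_-$. There are $\lessapprox V$ choices of $(c_1,c_2)$, and then $O(Z)$ choices of $b_1=\pm b_2$, since $|q_1|\le Z$. Summing over $P_0$, each $\mathbf b$ gives $\lessapprox V+T^{1/2}$ pairs.
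\item Suppose that $P_-=P_+=0$, so $P_0\ne0$. There are $O(ZT^{1/2})$ choices of $\mathbf b$, hence $\lessapprox ZVT^{1/2}$ pairs with $P_0\ne\pm2l_1$. Otherwise $P_0=\pm4b_1c_1$, which leaves $\lessapprox V$ choices of $\mathbf b$ and $\lessapprox VT^{1/2}$ pairs.\qedhere
\end{itemize}
\end{proof}

\section{The fourth moment-I}\label{sec3}

We prove Theorems \ref{thmC} and \ref{thmD} together. Let $H=T^\theta$, and consider two cases.
\begin{itemize}
\item \emph{Case I:} $\frac12<\theta\le\frac34$, $\delta=1$, and $\psi(v)dv$ in \eqref{filter} is replaced by the unit mass at $0$, so that $F_\phi=f_\phi$.
\item \emph{Case II:} $\frac13\le\theta<\frac12$ and $\delta^2=HT^{-1/2}$.
\end{itemize}
In both cases $T^{-1/12}\le\delta\le1$. We shall prove
\begin{equation}\label{goal}
\mathcal Q:=\sum_{\phi\in\mathcal E(T,H)}L_\phi\int_\Xi\int_I|F_\phi|^4\,du\,d\xi\quad
\begin{cases}\ll HT&\text{in Case I},\\ \lessapprox\delta^2HT&\text{in Case II}.\end{cases}
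\end{equation}
Theorem \ref{thmC} follows, after subdividing the window if $\theta>3/4$, and Theorem \ref{thmD} follows by \eqref{weights}.

\subsection{Reduction via the pre-trace formula}
For a member $\chi$ of the partition of unity, put
\begin{gather*}
\mathcal K_\gamma(t,u,\xi)=\iint k_{t,\chi}\Big(D_\gamma\Big(u+\frac{v_1}{\delta T},u+\frac{v_2}{\delta T}\Big)\Big)e^{i\xi(v_1+v_2)/\delta}\psi(v_1)\psi(v_2)\,dv_1dv_2,\\
\mathcal M(\chi)=\frac1T\sum_n\frac1n\int_\Xi\int_I\int_{T-2H}^{T+2H}\Big|\sum_{\gamma\in M_n}\mathcal K_\gamma(t,u,\xi)\Big|^2dt\,du\,d\xi.
\end{gather*}
Here $n\le3T$, and also $nY\le100T$ if $\chi=\chi_Y$. Only $O(\log T)$ functions $\chi$ occur.

\begin{lemma}\label{reduce}
We have $\mathcal Q^{1/2}\ll H^{1/2}T^{3/8+\epsilon}+\sum_\chi\mathcal M(\chi)^{1/2}$.
\end{lemma}
\begin{proof}
Apply Lemma \ref{sieve} with $b_\phi=\omega(\frac{t_\phi-T}H)F_\phi(u,\xi)^2$, and integrate in $u$ and $\xi$. Let $g(r)=\frac1{2\pi}\int\omega(\frac{t-T}H)e^{irt}dt$, so that
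\[
\omega\Big(\frac{t_\phi-T}H\Big)e^{irt_\phi}=\int g(r-r')e^{ir't_\phi}dr'.
\]
Outside $[-1,1]$, $g$ and its derivatives are negligible and decay rapidly. If $n\cosh r\le3T$, the functions $\chi$ allowed for this $n$ sum to $1$ on $[r-1,r+1]$. Inserting their sum, we get
\[
\omega\Big(\frac{t_\phi-T}H\Big)e^{irt_\phi}=\frac1{2\pi}\sum_\chi\int\omega\Big(\frac{t-T}H\Big)e^{irt}h_{t,\chi}(t_\phi)\,dt+O(T^{-K}t_\phi^{-10}),
\]
where the added terms $\hat\chi(t+t_\phi)$ are also covered by the error. Now sum over $\phi$, use Minkowski's inequality in $\chi$, and apply Plancherel's theorem in $r$. This gives
\begin{equation}\label{spec}
\mathcal Q^{1/2}\ll1+\sum_\chi\bigg(\frac1T\sum_n\int_\Xi\int_I\int_{T-2H}^{T+2H}\Big|\sum_\phi h_{t,\chi}(t_\phi)\lambda_\phi(n)F_\phi^2\Big|^2dt\,du\,d\xi\bigg)^{1/2}.
\end{equation}
The inner sum may be taken over all cusp forms, as $F_\phi=0$ for odd $\phi$.

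Apply the $n$th Hecke operator to the pre-trace formula \cite[Theorem 7.4]{Iw}, and then apply \eqref{filter} in both variables. The inner sum in \eqref{spec} becomes $\frac1{2\sqrt n}\sum_{\gamma\in M_n}\mathcal K_\gamma$, minus the contributions of the constant function and the Eisenstein series. The former is negligible, because $h_{t,\chi}(i/2)$ is.

For the latter, let $I'$ be a compact neighborhood of $I$ and $E_\tau(u)=E(ie^u,\frac12+i\tau)$. For $|\tau|\ge1$, Young proved $\sup_{I'}|E_\tau|\ll|\tau|^{3/8+\epsilon}$ \cite[Theorem 1.1]{Y1} and $\int_{I'}|E_\tau|^2\ll|\tau|^\epsilon$ \cite[Theorem 1.1]{Y2}. Thus $\int_{I'}|E_\tau|^4\lessapprox T^{3/4}$ for $|\tau|\asymp T$, and other $\tau$ contribute negligibly. The Hecke eigenvalues of $E_\tau$ are bounded by the divisor function, and $\int|h_{t,\chi}|\ll1$. So the Eisenstein term has squared $L^2(I)$-norm $\lessapprox T^{3/4}$, uniformly in $n,t,\xi$. It contributes $\lessapprox H^{1/2}T^{3/8}$ to \eqref{spec}, and $\epsilon$ is arbitrary.
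\end{proof}

Since $\delta^2\ge T^{-1/6}$, the first term in Lemma \ref{reduce} is acceptable for \eqref{goal}.

\subsection{Very small displacements}

\begin{lemma}\label{small}
We have $\mathcal M(\chi_*)\ll\delta^2HT$.
\end{lemma}
\begin{proof}
We first separate the scalar matrices, for which $n=a^2$. In Case I they contribute $\ll T^{-1}\sum_aa^{-2}HT^2\ll HT$. In Case II their kernel depends only on $v_1-v_2$, so integration by parts in $v_1+v_2$ gives $\mathcal K_\gamma\ll T\delta^K$, which is negligible.

The shifts by $v_i/(\delta T)$ change $D_\gamma$ by at most $2/(\delta T)$. By Lemma \ref{kernel}, $\mathcal K_\gamma$ therefore vanishes unless $D_\gamma(u)\ll T^{-1/2}$, and $|\mathcal K_\gamma|^2\ll\delta^{-1}T^2(1+TD_\gamma(u))^{-1}$. After a dyadic subdivision, it suffices to treat the non-scalar $\gamma$ with $n\asymp N$ and $D_\gamma(u)\le r$, where $T^{-1}\le r\ll T^{-1/2}$, with $|\mathcal K_\gamma|^2$ replaced by $T/(\delta r)$.

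These matrices have entries $O(N^{1/2})$, and $|m|,|q|\ll N^{1/2}r\ll1$. Let $\mathcal N(u)$ count the nonzero triples $(m,b,c)$ obeying these bounds. Then $\mathcal N(u)\ll N^{1/2}$, and $\int_I\mathcal N\ll Nr$ by \eqref{qcount}; note that $b=c=0$ is possible only if $N^{1/2}r\gg1$. Since $4n=s^2-m^2-4bc$, the two triples of a pair determine $s_1^2-s_2^2$. So there are $\lessapprox\mathcal N(u)^2$ pairs with $s_1^2\ne s_2^2$. If $s_1^2=s_2^2$, then $\gamma_1$ and $m_2$ determine $b_2c_2$. As $q_2\ll1$, this leaves $\lessapprox1$ choices of $(b_2,c_2)$, and so $\lessapprox N^{1/2}\mathcal N(u)$ pairs. The contribution to $\mathcal M(\chi_*)$ is thus
\[
\lessapprox\frac{H}{TN}\cdot\frac T{\delta r}\cdot N^{3/2}r\ll\frac{HT^{1/2}}\delta\le\delta^2HT^{3/4}.\qedhere
\]
\end{proof}

\section{The fourth moment-II}

It remains to bound $\mathcal M(\chi_Y)$. Let $\mathcal M(Y,N)$ be the part with $N\le n<2N$, and put $R=N\max(1,Y)\ll T$, so that $NY=R\rho$. By positivity, we may enlarge the range of $t$ to one of length $G\ge H$. We choose
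\[
G=H,\quad\delta_1=1\quad\text{in Case I},\qquad\qquad G=\min(H/\varpi,T^{3/4}),\quad\delta_1=\delta T^\epsilon\quad\text{in Case II}.
\]
Since $\varpi\le\rho$, in both cases
\begin{equation}\label{params}
\delta\ge T^{-1/12},\qquad\rho\ge T^{-1/2},\qquad G\le T^{3/4},\qquad G\rho\ge\delta^{-3}.
\end{equation}

\subsection{The amplitude}

\begin{lemma}\label{amp}
For $t=T+O(G)$ we have, up to a negligible error,
\[
\mathcal K_\gamma=\tfrac12(T/Y)^{1/2}\Big(\mathcal A_\gamma(t,u,\xi)e^{-itD_\gamma(u)}+\overline{\mathcal A_\gamma(t,u,-\xi)}e^{itD_\gamma(u)}\Big),
\]
where $\mathcal A_\gamma$ is supported on $\sinh D_\gamma(u)\asymp Y$ and
\begin{equation}\label{ampbound}
\partial_t^i\partial_u^j\mathcal A_\gamma\ll(\delta T)^{-i}(\delta\rho)^{-j}\Big(1+\frac{|\xi-\partial_1D|+|\xi-\partial_2D|}\delta\Big)^{-K}.
\end{equation}
\end{lemma}
\begin{proof}
In Case I this is Lemma \ref{kernel}. In Case II, insert that lemma in the definition of $\mathcal K_\gamma$, and expand $D_\gamma$ to first order about $(u,u)$. The shifts are $O((\delta T)^{-1})=o(\rho)$, and the remainder changes the phase by $O((\delta^2T\rho)^{-1})=O(1)$. We absorb the remainder into the amplitude and obtain
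\[
\mathcal A_\gamma=\iint a(t,u,v_1,v_2)\exp\Big(\frac i\delta\sum_{l=1}^2v_l\Big(\xi-\frac tT\partial_lD\Big)\Big)dv_1dv_2.
\]
Here $a$ is supported in $|v_l|\le1$, and $\partial_t^i\partial_u^j\partial_v^\alpha a\ll T^{-i}\rho^{-j}$. Differentiate, integrate by parts in $v$, and use $|t/T-1|\ll\delta$.
\end{proof}

On the support of $\mathcal A_\gamma$ we have $A\asymp R$ and $B\asymp R\rho^2$, and the largest entry of $\gamma$ has size $\asymp R^{1/2}$. In Case I we say that $\gamma$ is \emph{active} at $u$ if $\sinh D_\gamma(u)\asymp Y$.

In Case II, $\mathcal A_\gamma$ and its derivatives are negligible unless $|\xi-\partial_lD|\le\delta_1$ for $l=1,2$. As $\xi\in\Xi$, this implies
\begin{equation}\label{slope}
\tfrac13\le|D'|\le\tfrac53 .
\end{equation}
By \eqref{d1}, it also implies $\sigma\mu\le\delta_1^2$ and $\max(\sigma,\mu)\ge\frac16$. Hence
\begin{equation}\label{types}
\sigma\le6\delta_1^2,\ \ \mu\ge\tfrac16\qquad\text{or}\qquad\mu\le6\delta_1^2,\ \ \sigma\ge\tfrac16.
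\end{equation}
We separate these alternatives by multiplying $\mathcal A_\gamma$ by $\omega(20\sigma)$ and by $1-\omega(20\sigma)$, which preserves \eqref{ampbound}. By the triangle inequality, the two pieces may be treated separately \emph{before} the square is opened. So we fix one alternative, and say that $\gamma$ is \emph{active} at $u$ if $\sinh D_\gamma(u)\asymp Y$, and both \eqref{slope} and that alternative hold. At such points \eqref{d1} and \eqref{d2} give
\begin{equation}\label{fold}
D''=\big(2-\tfrac12(D')^2\big)\big(\tanh\tfrac D2\big)^{\pm1}+O(\delta_1^2/\rho),\qquad D''\gg\rho,
\end{equation}
with a sign that depends only on the alternative.

As $\Xi$ is symmetric, the two terms in Lemma \ref{amp} have the same norm. Take a smooth compactly supported $W\ge1_I$ and open the square. In both cases, up to a negligible error,
\begin{gather}
\mathcal M(Y,N)\ll\frac1{R\rho}\sum_{(\gamma_1,\gamma_2)}|\mathcal I(\gamma_1,\gamma_2)|,\label{pairs}\\
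\mathcal I(\gamma_1,\gamma_2)=\int_\Xi\iint\omega\Big(\frac{t-T}{2G}\Big)W(u)\mathcal A_{\gamma_1}\overline{\mathcal A_{\gamma_2}}\,e^{-it\Phi(u)}\,dt\,du\,d\xi,\qquad\Phi=D_1-D_2.\notag
\end{gather}
The sum is over pairs with $N\le n<2N$ and entries $O(R^{1/2})$. By \eqref{ampbound}, integration in $\xi$ always gains a factor $\delta$.

\subsection{Diagonal contribution}

\begin{lemma}\label{diag}
The diagonal pairs contribute $O\big(G\delta(R^{1/2}+\delta_1R\varpi)\big)$ to \eqref{pairs}.
\end{lemma}
\begin{proof}
By Lemma \ref{count}(1), it is enough to show that
\[
\sum_\gamma\meas\{u:\gamma\text{ is active at }u\}\ll R\rho\,(R^{1/2}+\delta_1R\varpi).
\]
Let $Y\le1$. Then $s\ll R^{1/2}$ and $m,q\ll R^{1/2}\rho$. In Case II, the bound for $s$ or for $m$ improves by the factor $\delta_1$. So there are $O(R^{1/2}+\delta_1R\rho)$ choices of $(s,m)$. For each, the sum over $(b,c)\ne(0,0)$ is $O(R\rho)$ by \eqref{qcount}. The term $b=c=0$ occurs only if $R\rho^2\asymp m^2\ge1$, and is then $O(R\rho)$ as well.

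Let $Y>1$, so that $\rho=1$ and $R\varpi=N$. Here we simply count matrices. In Case I, some entry has size $\asymp R^{1/2}$. Given it and its two neighbors, the condition $n\asymp N$ leaves $O(1+NR^{-1/2})$ values for the opposite entry. This gives $O(R^{3/2}+RN)$ matrices. In Case II, choose $b$, $c$ and the small one of $s,m$, in $O(R(1+\delta_1R^{1/2}))$ ways. The other has size $\asymp R^{1/2}$, so $s^2-m^2-4bc\asymp N$ leaves $O(1+NR^{-1/2})$ values for it. This gives $O(R^{3/2}+\delta_1RN)$ matrices.
\end{proof}

\subsection{Off-diagonal contribution}

\begin{lemma}\label{off}
The pairs with $P\ne0$ contribute $\lessapprox\delta^4T^{3/2}$ to \eqref{pairs}.
\end{lemma}

The proof occupies this subsection.

\subsubsection{Localization to tangencies}
We measure derivatives at scale $\rho$, by writing
\[
[\Phi]_j=\rho^{j-1}|\Phi^{(j)}(u)|,\qquad[P]_j=\rho^{j-2}|P^{(j)}(u)|/R.
\]
Suppose that both matrices are active at $u$. Then $P=\Omega\Phi$, where $\Omega=2n\int_0^1\sinh(D_2+x\Phi)\,dx$ satisfies $\Omega\asymp R\rho$ and $\Omega^{(j)}\ll R\rho^{1-j}$. By Leibniz's rule and $\rho\le1$,
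\begin{equation}\label{jets}
[\Phi]_j\ll\sum_{i\le j}[P]_i,\qquad[P]_j\ll\sum_{i\le j}[\Phi]_i,\qquad\|P\|\ll R\sum_{i\le2}[P]_i.
\end{equation}
We claim that, for each $j$,
\begin{equation}\label{flat}
[\Phi]_j+[P]_j\ll\delta_1^2+[\Phi]_0+[\Phi]_1.
\end{equation}
By \eqref{jets} and $P'''=4P'$, it suffices to bound $[\Phi]_2$. In Case I we have $[\Phi]_2\ll1$. In Case II, subtract the formulas \eqref{fold} for $\gamma_1$ and $\gamma_2$.

Now put
\[
\eta_0=\frac{T^\epsilon}{G\rho},\qquad\eta_1=\frac{T^{2\epsilon}\delta}{(T\rho)^{1/2}}.
\]
Both are at most $\delta_1^2$ if $\epsilon$ is small. Let $\mathcal U$ be the set of $u$ in the support of $W$ at which both matrices are active, $[\Phi]_0\le\eta_0$, and $[\Phi]_1\le\eta_1$. We claim that, up to a negligible error,
\begin{equation}\label{local}
\mathcal I(\gamma_1,\gamma_2)\ll G\delta\,\meas\mathcal U.
\end{equation}
Substitute $t=T+Gx$. The integral in $t$ becomes $Ge^{-iT\Phi(u)}\mathcal B(u,G\Phi(u),\xi)$. Since $G\le\delta T$, \eqref{ampbound} shows that $\mathcal B$ is a Schwartz function of its second argument, and that a derivative in its first argument costs $O((\delta\rho)^{-1})$. Thus $\mathcal B$ and its derivatives are negligible unless both matrices are active and $[\Phi]_0\le\eta_0$.

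Split the integral in $u$ with the cutoff $\omega(2\Phi'/\eta_1)$. The part carrying this cutoff satisfies \eqref{local}. In the other part $|\Phi'|\ge\eta_1/2$, and wherever $\mathcal B$ is not negligible, \eqref{flat} gives
\[
|\Phi^{(j+1)}|\ll|\Phi'|\,\rho^{-j}\,\delta_1^2/\eta_1\qquad(j\ge1).
\]
So a derivative falling on the cutoff, on $1/\Phi'$, or on $\mathcal B(u,G\Phi(u),\xi)$ costs $O(\delta_1^2/(\rho\eta_1)+1/(\delta\rho)+G|\Phi'|)$. Each integration by parts against $e^{-iT\Phi}$ therefore gains
\[
\frac{\delta_1^2}{T\rho\eta_1^2}+\frac1{T\delta\rho\eta_1}+\frac GT\ll T^{-2\epsilon},
\]
by \eqref{params}. This part is negligible, which proves \eqref{local}.

It remains to show that
\begin{equation}\label{target}
\frac{G\delta}{R\rho}\sum_{P\ne0}\meas\mathcal U\lessapprox\delta^4T^{3/2}.
\end{equation}
On $\mathcal U$, \eqref{jets} and \eqref{flat} give
\begin{equation}\label{onU}
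[P]_0\ll\eta_0,\qquad[P]_1\ll\eta_0+\eta_1,\qquad[P]_2\ll\delta_1^2,
\end{equation}
and \eqref{disc} gives
\begin{equation}\label{discU}
\disc P\ll R^2\rho^2\big([P]_0^2+[P]_0[P]_2+[P]_1^2\big).
\end{equation}
We take the support of $W$ to be an interval. The functions $e^{D_i}$, $\sigma_i$, $\mu_i$ and $D_i^{(j)}$, $1\le j\le3$, are algebraic in $e^u$ of bounded degree. Hence $\mathcal U$, and each subset of it defined below, is a union of $O(1)$ intervals.

\subsubsection{Special pairs}
Fix $u$. If $u\in\mathcal U$ for a special pair, then $\|P\|\ll|P|+|P'|\ll R\rho(\eta_0+\eta_1)$ and $m_1,q_1\ll T^{1/2}\rho$. We apply Lemma \ref{count}(3), use $\rho(\eta_0+\eta_1)\lessapprox G^{-1}+\delta T^{-1/2}$, and integrate in $u$. The special pairs contribute to the left side of \eqref{target}
\[
\lessapprox G\delta T^{1/2}\Big(\frac1G+\frac\delta{T^{1/2}}\Big)\Big(\frac TG+T^{1/2}\Big)\ll\frac{\delta T^{3/2}}G+\delta T+\delta^2GT^{1/2}.
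\]
This is $O(\delta^4T^{3/2})$ by \eqref{params}.

\subsubsection{Generic pairs: ordinary tangencies}
Let $C_0$ be a large constant. If $\eta_1<\eta_0$, let $\mathcal U_2$ be the part of $\mathcal U$ on which $[P]_2\le C_0\eta_0$. If $\eta_1\ge\eta_0$, let $\mathcal U_2$ be empty. Put $\mathcal U_1=\mathcal U\setminus\mathcal U_2$. Then
\[
\meas\mathcal U_1\ll R\rho\eta_1/\|P\|.
\]
For $\eta_1\ge\eta_0$ this follows from \eqref{onU} and \eqref{sublevel}. For $\eta_1<\eta_0$, \eqref{jets} shows that $[\Phi]_2\gg[P]_2\gg\|P\|/R$ on $\mathcal U_1$. Thus $|\Phi''|\gg\|P\|/(R\rho)$ and $|\Phi'|\le\eta_1$ there, and the bound follows again.

If $\mathcal U$ is not empty, then \eqref{onU} and \eqref{discU} give
\[
\disc P\ll R^2\rho^2(\eta_0\delta_1^2+\eta_1^2)\lessapprox\mathcal D_1:=\delta^2T^2\rho/G,
\]
and $\mathcal D_1\ge1$. By Lemma \ref{count}(2), the sets $\mathcal U_1$ contribute to the left side of \eqref{target}
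\[
\lessapprox G\delta\eta_1\big(\mathcal D_1+(T\mathcal D_1)^{1/2}\big)\lessapprox\delta^4T^{3/2}\rho^{1/2}+\delta^3TG^{1/2}\ll\delta^4T^{3/2}.
\]

\subsubsection{Generic pairs: close tangencies}
Suppose that $\mathcal U_2$ is not empty. Then $\|P\|\ll R\eta_0$ and $\disc P\lessapprox(T/G)^2$, and \eqref{sublevel} gives
\begin{equation}\label{U2}
\meas\mathcal U_2\ll R\rho\eta_0/\|P\|.
\end{equation}
By Lemma \ref{count}(2), the sets $\mathcal U_2$ contribute
\begin{equation}\label{close}
\lessapprox\frac{\delta T^2}{G^2\rho}+\frac{\delta T^{3/2}}{G\rho}.
\end{equation}
The second term is at most $\delta^4T^{3/2}$ by \eqref{params}. So is the first, provided that $G^2\rho\ge\delta^{-3}T^{1/2}$. This holds in Case I. It also holds in Case II if $\varpi\le T^{-1/12}$, for then $G^2\rho\ge\min(H^2/\varpi,T)\ge T^{3/4}$.

We are left with Case II and $\varpi>T^{-1/12}$, where $G=H/\varpi$. Here we improve \eqref{U2} by means of the third derivative. Subtracting the equations \eqref{d3} for $\gamma_1$ and $\gamma_2$, we find on $\mathcal U$ that
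\[
\rho^2\Phi'''=\frac{3\rho^2D_2'D_2''\sinh\Phi}{\sinh D_1\sinh D_2}+O([\Phi]_1+[\Phi]_2).
\]
By \eqref{slope} and \eqref{fold}, the main term has absolute value $\gg\rho^4Y^{-2}[\Phi]_0=\varpi^2[\Phi]_0$. With \eqref{jets}, this yields
\[
[\Phi]_1+[\Phi]_2+[\Phi]_3\gg\Lambda:=\varpi^2\|P\|/R.
\]
If $\Lambda/\eta_1$ exceeds a large constant, then $\mathcal U$ splits into $O(1)$ intervals, on each of which $[\Phi]_2\gg\Lambda$ throughout or $[\Phi]_3\gg\Lambda$ throughout. Since $|\Phi'|\le\eta_1$, we get $\meas\mathcal U\ll\rho(\eta_1/\Lambda)^{1/2}$. The same bound holds when $\Lambda\ll\eta_1$, because $|D_1'|\ge\frac13$ on $\mathcal U$, while $D_1$ stays in an interval of length $O(\rho)$. As $\|P\|\ll R\eta_0$, we conclude that
\[
\meas\mathcal U_2\ll\frac1\varpi\Big(\frac{\eta_1}{\eta_0}\Big)^{1/2}\frac{R\rho\eta_0}{\|P\|}.
\]
Using the better of this bound and \eqref{U2}, we may replace the first term of \eqref{close} by
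\[
\frac{\delta T^2}{G^2\rho}\cdot\frac1\varpi\Big(\frac{\delta G\rho^{1/2}}{T^{1/2}}\Big)^{1/2}
=\frac{\delta^{3/2}T^{7/4}\varpi^{1/2}}{H^{3/2}\rho^{3/4}}
\le\delta^4T^{3/2}\cdot\frac{T^{1/4}}{\delta^{5/2}H^{3/2}\varpi^{1/4}}.
\]
The last fraction is at most $T^{\frac14+\frac5{24}-\frac12+\frac1{48}}=T^{-1/48}$. This proves \eqref{target}, and hence Lemma \ref{off}.\qed

\subsection{Completion of the proof of Theorems \ref{thmC} and \ref{thmD}}
Summing Lemmas \ref{diag} and \ref{off} over dyadic $N$, we obtain
\[
\mathcal M(\chi_Y)\ll G\delta T^{1/2}+G\delta\delta_1T\varpi+\delta^4T^{3/2+C\epsilon}.
\]
In Case I this is $O(HT\varpi+HT^{1-c})$ for some $c>0$, if $\epsilon$ is small. Since $\sum_Y\varpi^{1/2}\ll1$, it follows that $\sum_Y\mathcal M(\chi_Y)^{1/2}\ll(HT)^{1/2}$. In Case II we have $G\le T^{3/4}\le\delta HT^{1/2}$, $G\varpi\le H$ and $\delta^2T^{1/2}=H$, so $\mathcal M(\chi_Y)\lessapprox\delta^2HT$. In both cases, Lemmas \ref{reduce} and \ref{small} now give \eqref{goal}.\qed

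\section{Application to nodal domains}

After shortening $\beta$, and applying $z\mapsto-1/z$ if necessary, we may assume that $I\subset(0,\infty)$. Let $S_\beta(\phi)$ be the number of sign changes of $f_\phi$ in $I$. For even $\phi$, the topological argument of \cite[(6)]{GRS} gives
\begin{equation}\label{top}
N^\beta(\phi)\ge\tfrac12S_\beta(\phi)+1.
\end{equation}

\subsection{Frequencies of the restriction}
Fix a nonzero smooth function $0\le w\le1$ supported in the interior of $I$, and put
\[
d\nu_\phi(\xi)=\frac{t_\phi}{2\pi}\big|\widehat{wf_\phi}(t_\phi\xi)\big|^2d\xi.
\]
The next lemma is essentially Theorem 3.1 of Jang and Jung \cite{JJ}; compare \cite[Theorem 1.2]{Zenz}. Since \cite{JJ} treats compact surfaces, we recall the argument, which is local.

\begin{lemma}\label{que}
There is $c_w>0$ such that, as $t_\phi\to\infty$ through even forms, $(1-\xi^2)^2d\nu_\phi$ converges against bounded continuous functions to $c_w(1-\xi^2)^{3/2}1_{[-1,1]}d\xi$.
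\end{lemma}
\begin{proof}
The measures are positive and even, so by the method of moments it suffices to prove, for $j\ge0$, that
\begin{equation}\label{moments}
\int\xi^{2j}(1-\xi^2)\,d\nu_\phi\to c_w\int_{-1}^1\xi^{2j}\sqrt{1-\xi^2}\,d\xi.
\end{equation}
Use Fermi coordinates $(u,x)$ near $\beta$, with metric $\mathsf g$. Put $\lambda=\frac14+t_\phi^2$ and $\Psi=(t_\phi^{-1}\partial_u)^j\phi$. As $\partial_u$ is a Killing field, $\Psi$ is a local eigenfunction, and it is even in $x$. The tensor
\[
\mathsf T=\lambda^{-1}\big(2\,d\Psi\otimes d\Psi-|d\Psi|^2\mathsf g\big)+\Psi^2\mathsf g
\]
is divergence free. By \cite{Lin,Sou}, the microlocal lifts of $\phi$ converge to the normalized Liouville measure. Hence $\mathsf T$ converges weakly to the smooth tensor $\mathsf T_\infty$ given by $6/\pi$ times the mean of $\zeta(\partial_u)^{2j}\zeta\otimes\zeta$ over unit covectors $\zeta$. Moreover, no mass of $\Psi^2+\lambda^{-1}|d\Psi|^2$ accumulates on $x=0$.

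Contract both tensors with a compactly supported vector field equal to $w^2\partial_x$ on $x=0$, and apply the divergence theorem on $x>0$. This gives
\[
\int_{x=0}w^2\big(\Psi^2-\lambda^{-1}(\partial_u\Psi)^2\big)du\to\int_{x=0}w^2\,\mathsf T_\infty(\partial_x,\partial_x)\,du.
\]
The limit is the right side of \eqref{moments}, with $c_w=6\pi^{-2}\int w^2$. By Plancherel's theorem, the two left sides differ by $O\big(t_\phi^{-1}\sum_{i\le j+1}\int_I|(t_\phi^{-1}\partial_u)^if_\phi|^2\big)$. This tends to zero, by the trace inequality on the strip $|x|\le t_\phi^{-1}$ and the absence of limiting mass on $x=0$.
\end{proof}

\subsection{The exact order}
We use the negative correlation argument of \cite{JJ,JY,Zenz}. Inequality \eqref{zenz} below appears in \cite{Zenz}.

\begin{proof}[Proof of Theorem \ref{thmB}]
Since $\cos\pi\xi<0$ near $\xi=\pm1$, removing small neighborhoods of these points with a continuous cutoff can only increase $\int\cos(\pi\xi)d\nu_\phi$. Apply Lemma \ref{que} and shrink the neighborhoods. We get
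\[
\limsup_{t_\phi\to\infty}\int(wf_\phi)(u)\,(wf_\phi)\Big(u+\frac\pi{t_\phi}\Big)du=\limsup_{t_\phi\to\infty}\int\cos(\pi\xi)\,d\nu_\phi\le\pi c_wJ_0(\pi)<0.
\]
The integrand on the left is negative only on a set of measure at most $\pi S_\beta(\phi)/t_\phi$. H\"older's inequality therefore gives, for large $t_\phi$,
\begin{equation}\label{zenz}
S_\beta(\phi)\int_If_\phi^4\,du\gg t_\phi.
\end{equation}
By \eqref{top}, \eqref{weights} and Theorem \ref{thmC}, with all sums over $\mathcal E(T,T^\theta)$,
\[
\sum\Big(\frac{t_\phi}{N^\beta(\phi)}\Big)^{1/2}\ll\Big(\sum L_\phi^{-1}\Big)^{1/2}\Big(\sum L_\phi\int_If_\phi^4\,du\Big)^{1/2}\ll T^{1+\theta}.
\]
Each form with $N^\beta(\phi)\le\eta t_\phi$ contributes at least $\eta^{-1/2}$ to the left side.
\end{proof}

\subsection{Shorter windows}
In \cite{GRS,Jung}, the $L^1$-norm on $\beta$ is compared with the largest integral of $\phi$ over a subsegment. We use a negative Sobolev norm in its place:
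\[
M(\phi)=\int|\hat f_\phi(\tau)|^2(1+|\tau|)^{-1+\epsilon}d\tau.
\]

\begin{lemma}\label{L1}
For even $\phi$ we have $\|f_\phi\|_{L^1(I)}^2\ll N^\beta(\phi)M(\phi)$. For $1\le H\le T/2$ we have $\sum_{\phi\in\mathcal E(T,H)}M(\phi)\lessapprox H$.
\end{lemma}
\begin{proof}
The function $\varsigma=1_I\operatorname{sgn}f_\phi$ has at most $S_\beta(\phi)+2\le2N^\beta(\phi)$ jumps. Hence $\|\varsigma(\cdot+v)-\varsigma\|_2^2\ll N^\beta(\phi)|v|$. Averaging over $|v|\le2/U$ and using Plancherel's theorem, we get $\int_{|\tau|\ge U}|\hat\varsigma|^2\ll N^\beta(\phi)/U$. Thus
\[
\int|\hat\varsigma(\tau)|^2(1+|\tau|)^{1-\epsilon}d\tau\ll N^\beta(\phi).
\]
Since $\|f_\phi\|_{L^1(I)}=\int f_\phi\varsigma$, the first claim follows from the Cauchy--Schwarz inequality.

By \eqref{fourier}, $|\hat f_\phi(\tau)|$ is a constant multiple of $|c_\phi\Gamma(\frac14+i\frac{\tau+t_\phi}2)\Gamma(\frac14+i\frac{\tau-t_\phi}2)L(\frac12+i\tau,\phi)|$. Stirling's formula gives
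\[
|\hat f_\phi(\tau)|^2\ll\frac{|L(\frac12+i\tau,\phi)|^2}{L_\phi}\cdot\frac{e^{-\pi\max(0,|\tau|-t_\phi)}}{t_\phi^{1/2}(1+|t_\phi-|\tau||)^{1/2}}.
\]
As in \cite{Jung}, we use Jutila's estimate \cite{Jut}
\[
\sum_{U\le t_\phi\le U+1}L_\phi^{-1}|L(\tfrac12+i\tau,\phi)|^2\ll(U+|\tau|^{2/3})^{1+\epsilon}.
\]
For $U\asymp T$, it shows that the sum of $M(\phi)$ over this unit window is
\[
\lessapprox1+U^{1/2}\int_0^{2U}\frac{d\tau}{(1+\tau)(1+|U-\tau|)^{1/2}}\lessapprox1.
\]
Now add up $O(H)$ unit windows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
Write $\epsilon_0$ for the constant $\epsilon$ in the statement. For $\theta=\frac12$, apply Theorem \ref{thmB} to the window of length $T^{1/2+\epsilon_0/6}$, with $\eta=2T^{-\epsilon_0}$. So let $\frac13\le\theta<\frac12$, $H=T^\theta$, $\delta=T^{\theta/2-1/4}$ and $\phi\in\mathcal E(T,H)$.

Let $\tilde F_\phi$ be defined by \eqref{filter} with $wf_\phi$ in place of $f_\phi$. By Plancherel's theorem and Lemma \ref{que},
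\[
\int_\Xi\int_{\mathbb R}|\tilde F_\phi|^2du\,d\xi=\int_{\mathbb R}\int_\Xi\Big|\hat\psi\Big(\frac{\xi+xt_\phi/T}\delta\Big)\Big|^2d\xi\,d\nu_\phi(x)\gg\delta\,\nu_\phi\big([\tfrac14,\tfrac34]\big)\gg\delta.
\]
The function $\tilde F_\phi$ is supported in $u\in I$. The standard bound $f_\phi\ll T^{1/2}$ on $I$ gives $\tilde F_\phi=wF_\phi+O(\delta^{-1}T^{-1/2})$, and this error is $o(\delta^{1/2})$. Hence $\iint|F_\phi|^2\gg\delta$, where from now on $\iint$ is taken over $\Xi\times I$, and the same holds with the weight $w^2$. Also $\iint w|F_\phi|\ll\|f_\phi\|_{L^1(I)}$. By H\"older's inequality and Lemma \ref{L1},
\[
\delta^3\ll\Big(\iint|wF_\phi|^2\Big)^3\le\Big(\iint|wF_\phi|\Big)^2\iint|F_\phi|^4\ll N^\beta(\phi)\,M(\phi)\iint|F_\phi|^4.
\]
We take square roots and sum over $\mathcal E(T,H)$. Lemma \ref{L1} and Theorem \ref{thmD} yield
\begin{equation}\label{last}
\sum N^\beta(\phi)^{-1/2}\ll\delta^{-3/2}\Big(\sum M(\phi)\Big)^{1/2}\Big(\sum\iint|F_\phi|^4\Big)^{1/2}\lessapprox\frac{HT}{(\delta T)^{1/2}}.
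\end{equation}
Since $\delta T=T^{3/4+\theta/2}$, the number of forms with $N^\beta(\phi)\le t_\phi^{3/4+\theta/2-\epsilon_0}$ is $\lessapprox HT^{1-\epsilon_0/2}$. This is $O(T^{1+\theta-\epsilon_0/3})$ once $\epsilon$ is small in terms of $\epsilon_0$.
\end{proof}

\begin{remark}
For $0<\theta<\frac13$, take $\delta=T^{-1/12}$, and bound the fourth moment in \eqref{last} by its sum over the larger set $\mathcal E(T,T^{1/3})$. The right side of \eqref{last} becomes $HT(T^{7/12}H)^{-1/2}$. So in these windows Theorem \ref{thmA} holds with the exponent $\frac7{12}+\theta$ in place of $\frac34+\frac\theta2$.
\end{remark}

\begin{thebibliography}{WWZ26}

\bibitem[AH26]{AH} E.~Assing and P.~Humphries, \emph{Spectral fourth moments of Hecke--Maa\ss{} cusp forms}, arXiv:2607.13518.

\bibitem[DLMF]{DLMF} \emph{NIST Digital Library of Mathematical Functions}, \url{https://dlmf.nist.gov}.

\bibitem[GRS13]{GRS} A.~Ghosh, A.~Reznikov, and P.~Sarnak, \emph{Nodal domains of Maass forms I}, Geom. Funct. Anal. \textbf{23} (2013), 1515--1568.

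\bibitem[HL94]{HL} J.~Hoffstein and P.~Lockhart, \emph{Coefficients of Maass forms and the Siegel zero}, Ann. of Math. (2) \textbf{140} (1994), 161--181.

\bibitem[Iwa02]{Iw} H.~Iwaniec, \emph{Spectral methods of automorphic forms}, 2nd ed., Graduate Studies in Mathematics 53, Amer. Math. Soc., 2002.

\bibitem[IS95]{IS} H.~Iwaniec and P.~Sarnak, \emph{$L^\infty$ norms of eigenfunctions of arithmetic surfaces}, Ann. of Math. (2) \textbf{141} (1995), 301--320.

\bibitem[JJ18]{JJ} S.~u.~Jang and J.~Jung, \emph{Quantum unique ergodicity and the number of nodal domains of eigenfunctions}, J. Amer. Math. Soc. \textbf{31} (2018), 303--318.

\bibitem[Jun16]{Jung} J.~Jung, \emph{Quantitative quantum ergodicity and the nodal domains of Hecke--Maass cusp forms}, Comm. Math. Phys. \textbf{348} (2016), 603--653.

\bibitem[JY19]{JY} J.~Jung and M.~P.~Young, \emph{Sign changes of the Eisenstein series on the critical line}, Int. Math. Res. Not. (2019); arXiv:1606.07782.

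\bibitem[Jut04]{Jut} M.~Jutila, \emph{The spectral mean square of Hecke $L$-functions on the critical line}, Publ. Inst. Math. (Beograd) (N.S.) \textbf{76(90)} (2004), 41--55.

\bibitem[KKL24]{KKL} D.~Kelmer, A.~Kontorovich, and C.~Lutsko, \emph{Sign changes along geodesics of modular forms}, arXiv:2409.17248.

\bibitem[KNS22]{KNS} I.~Khayutin, P.~D.~Nelson, and R.~S.~Steiner, \emph{Theta functions, fourth moments of eigenforms, and the sup-norm problem II}, arXiv:2207.12351.

\bibitem[KS20]{KS} I.~Khayutin and R.~S.~Steiner, \emph{Theta functions, fourth moments of eigenforms, and the sup-norm problem I}, arXiv:2009.07194.

\bibitem[Ki23]{Ki} H.~Ki, \emph{$L^4$-norms and sign changes of Maass forms}, arXiv:2302.02625.

\bibitem[Kuz80]{Kuz} N.~V.~Kuznetsov, \emph{The Petersson conjecture for cusp forms of weight zero and the Linnik conjecture. Sums of Kloosterman sums}, Mat. Sb. (N.S.) \textbf{111(153)} (1980), 334--383.

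\bibitem[Lin06]{Lin} E.~Lindenstrauss, \emph{Invariant measures and arithmetic quantum unique ergodicity}, Ann. of Math. (2) \textbf{163} (2006), 165--219.

\bibitem[Sou10]{Sou} K.~Soundararajan, \emph{Quantum unique ergodicity for $SL_2(\mathbb Z)\backslash\mathbb H$}, Ann. of Math. (2) \textbf{172} (2010), 1529--1538.

\bibitem[Ste23]{St} R.~S.~Steiner, \emph{Theta functions, fourth moments of eigenforms, and the sup-norm problem III}, arXiv:2311.16255.

\bibitem[SZ26]{SZ} Q.~Sun and Q.~Zhang, \emph{Quantum variance for Hecke--Maass cusp forms on the vertical geodesic}, arXiv:2610.27454.

\bibitem[TZ09]{TZ} J.~A.~Toth and S.~Zelditch, \emph{Counting nodal lines which touch the boundary of an analytic domain}, J. Differential Geom. \textbf{81} (2009), 649--686.

\bibitem[WWZ26]{WWZ} H.~Wang, X.~Wang, and T.~Zhu, \emph{Shifted convolution sums and quantitative quantum ergodicity in short spectral intervals}, arXiv:2612.42146.

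\bibitem[You18a]{Y1} M.~P.~Young, \emph{A note on the sup norm of Eisenstein series}, Q. J. Math. \textbf{69} (2018); arXiv:1504.03272.

\bibitem[You18b]{Y2} M.~P.~Young, \emph{Equidistribution of Eisenstein series on geodesic segments}, Adv. Math. \textbf{340} (2018), 1166--1218.

\bibitem[Zen26]{Zenz} P.~Zenz, \emph{Quantitative nodal domain count for Maa\ss{} forms}, arXiv:2610.31857.

\end{thebibliography}

\end{document}
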